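\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}

\title[Hartshorne's conjecture in codimension four]{Hartshorne's Conjecture for Arithmetically Cohen--Macaulay Varieties of Codimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a smooth arithmetically Cohen--Macaulay subvariety of codimension four in complex projective space $\PP^N$ is a complete intersection as soon as $N\geq 17$. No assumption is made on its degree or on its equations.
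\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the free resolutions of smooth subvarieties of codimension $4$ in a projective space of large dimension. Hartshorne \cite{H} conjectured that a smooth variety $X\subset\PP^N$ with $\dim X>\frac23N$ is a complete intersection. In codimension $4$ the predicted range is $N\geq 13$.

Let $S=\C[x_0,\ldots,x_N]$, and let $I\subset S$ be the ideal of a smooth variety $X$ of codimension $4$. Assume that $X$ is arithmetically Cohen--Macaulay (ACM), so that $S/I$ has a minimal graded free resolution
\begin{equation}\label{res}
\mathbb F:\quad 0\to F_4\to F_3\to F_2\to F_1\to S .
\end{equation}
Our main result (Theorem \ref{main}) says that $\mathbb F$ is a Koszul complex whenever $N\geq17$. So the conjecture holds for ACM varieties of codimension $4$, except possibly for $13\leq N\leq16$. We do not settle these four values; see Remark \ref{last}. As an application, we bound the codimension of the singular locus of a standard graded Cohen--Macaulay ring of codimension $4$; see Corollary \ref{cor}.

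For ACM varieties of codimension $2$ and $3$, the conjecture follows from the structure theorems of Hilbert--Burch and Buchsbaum--Eisenbud, together with the theorems of Barth and Larsen; see \cite{PS,BE}. Codimension $4$ is the first case with no such structure theorem. The general theory of Reid \cite{R} does not give the ideals explicitly, and the explicit results in \cite{CGNW} concern ideals with few generators. The earlier complete intersection criteria in this codimension that we know of restrict the degree of $X$ \cite{H,BEL,ESS,Deg}, the degrees of its equations \cite{BEL,IR}, or their number \cite{F}.

Our proof uses the self-duality of $\mathbb F$. We view a generator of $F_i$ and a dual generator of $F_{4-i}$ as twisted differential forms along $X$. Their product stays nonzero after multiplication by $h^{\dim X}$, where $h$ is the hyperplane class. On the other hand, the Atiyah class of the normal bundle shows that $h^{13}$ kills this product, unless the degree of the generator is a sum of Chern roots of the normal bundle. This determines the Hilbert series of $S/I$; see Theorems \ref{shifts} and \ref{hilb}.

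The material is arranged in the following way. Since some readers may come from commutative algebra, Section \ref{sec:geom} collects what we use about subvarieties of small codimension and about Atiyah classes. In Section \ref{sec:koszul} we express Gorenstein duality through differential forms. Section \ref{sec:shifts} computes the Hilbert series, and Section \ref{sec:main} contains the proof of the main theorem. Examples are given in Section \ref{sec:ex}.

\section{Background on subvarieties of small codimension}\label{sec:geom}

In Sections \ref{sec:geom}--\ref{sec:main}, unless we say otherwise, $X\subset\PP^N$ is a smooth irreducible ACM variety over $\C$ of codimension $4$ and dimension
$$n=N-4\geq13 .$$
We write $A=S/I$ for its coordinate ring, $\m=(x_0,\ldots,x_N)$, and $\cN$ for its normal bundle. The letter $h$ denotes the hyperplane class of $\PP^N$ and all of its restrictions.

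\subsection{Chern roots of the normal bundle}

\begin{theorem}[Barth \cite{B}, Larsen \cite{L}]\label{barth}
Let $Y\subset\PP^N$ be a smooth complex variety of dimension $m$ and codimension $c$. The restriction $H^i(\PP^N,\C)\to H^i(Y,\C)$ is an isomorphism for $i\leq m-c$. If $m\geq c+2$, then ${\rm Pic}(Y)$ is generated by $\cO_Y(1)$.
\end{theorem}

\begin{remark}\label{setup}
For $X$ this has the following consequences.
\begin{enumerate}[\rm (a)]
\item We have $\det\cN\cong\cO_X(s)$ for an integer $s$, and so $\omega_X\cong\cO_X(s-N-1)$. As $A$ is Cohen--Macaulay, its canonical module is $\bigoplus_tH^0(\omega_X(t))\cong A(s-N-1)$. Hence $A$ is Gorenstein and $F_4=S(-s)$ in \eqref{res}.
\item We have $H^{2i}(X,\C)=\C h^i$ for $i\leq4$. Hence there are complex numbers $\alpha_1,\ldots,\alpha_4$ with
$$c(\cN)=\prod_{i=1}^4(1+\alpha_ih).$$
By Hodge theory this also holds in $\bigoplus_pH^p(X,\Omega^p_X)$.
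\item We have $\sum\alpha_i=s$. The self-intersection formula gives $\prod\alpha_i=\deg X$, so no $\alpha_i$ is zero.
\end{enumerate}
\end{remark}

\begin{definition}
For $0\leq j\leq4$, let $\Sigma_j\subset\C$ be the set of sums $\sum_{i\in J}\alpha_i$, where $J\subset\{1,2,3,4\}$ has $j$ elements. Note that $\Sigma_{4-j}=s-\Sigma_j$.
\end{definition}

\subsection{The Atiyah class}

Let $\cG$ be a holomorphic vector bundle on $X$ with a Hermitian metric. Let $\theta(\cG)$ be $\frac{\sqrt{-1}}{2\pi}$ times the curvature of its Chern connection. This is a $\bar\partial$-closed $(1,1)$-form with values in ${\rm End}(\cG)$. Up to a constant it represents the Atiyah class of $\cG$; see \cite{At}. The next lemma is standard.

\begin{lemma}\label{atiyah}
Multiplication by $\theta(\cG)$ is the zero map
$$H^q(X,\Omega_X^p\otimes\cG)\to H^{q+1}(X,\Omega_X^{p+1}\otimes\cG).$$
In particular, $h$ annihilates $H^q(X,\Omega^p_X(t))$ for every integer $t\neq0$.
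\end{lemma}

\begin{proof}
Write the connection as $\nabla'+\bar\partial$. The curvature is $\nabla'\bar\partial+\bar\partial\nabla'$, and it sends a $\bar\partial$-closed form $y$ to the exact form $\bar\partial(\nabla'y)$. For the last claim, take $\cG=\cO_X(t)$, where $\theta(\cG)$ represents $th$.
\end{proof}

\subsection{Annihilating powers of $h$}

The Cayley--Hamilton theorem and Lemma \ref{atiyah} imply that the top Chern class of a bundle annihilates its cohomology. For the rank $6$ orthogonal bundle $\bigwedge^2\cN^*$ we can do better by one degree, because it comes from the rank $4$ bundle $\cN^*$.

\begin{lemma}\label{kill}
Let $j\in\{1,2\}$ and let $t\notin\Sigma_j$ be an integer. Set $k_1=4$ and $k_2=5$. Then $h^{k_j}$ annihilates
$$\mathbb H=\bigoplus_{p,q}H^q\Big(X,\ \Omega_X^p\otimes\textstyle\bigwedge^j\cN^*(t)\Big).$$
\end{lemma}

\begin{proof}
Let $\Theta$ be a $4\times4$ matrix over a commutative $\C$-algebra. Define scalars $e_k$, and operators $u_k$ on the $j$-th exterior power, by
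$$\det(1+z\Theta)=\sum_{k=0}^4e_kz^k,\qquad \textstyle\bigwedge^j(1+z\Theta)=\displaystyle\sum_{k=0}^ju_kz^k .$$
Regarding the $e_k$ and $u_k$ for a moment as variables of degree $k$, divide $\sum_k(-1)^ke_kz^{4-k}$ by the monic polynomial $U(z)=\sum_k(-1)^ku_kz^{j-k}$. Write the remainder as
$$\sum_{k=5-j}^4\rho_k(u,e)\,z^{4-k}.$$
Each $\rho_k$ is homogeneous of degree $k$.

Suppose that $\Theta$ is a diagonal complex matrix. On the basis vector indexed by $J$, the operator $u_k$ acts as the $k$-th elementary symmetric function of the eigenvalues indexed by $J$. So the $u_k$ commute, and $\rho_k(u,e)=0$. Diagonalizable matrices are dense, so these are polynomial identities in the entries of $\Theta$.

Apply them to $\Theta=-\theta(\cN^*)$, whose entries lie locally in the commutative algebra of even forms. Then $e_k$ is the $k$-th Chern form of $\cN$, and $u_k$ is a $\bar\partial$-closed $(k,k)$-form with values in ${\rm End}(\bigwedge^j\cN^*)$. Thus $\mathbb H$ is a module over the polynomial ring $\C[h,u_1,\ldots,u_j]$. By Remark \ref{setup}(b), the form $e_k$ acts on $\mathbb H$ as $\sigma_kh^k$, where $\sigma_k$ is the $k$-th elementary symmetric function of the $\alpha_i$. Moreover, $\theta(\bigwedge^j\cN^*(t))$ acts as $th-u_1$. By Lemma \ref{atiyah}, the module $\mathbb H$ is annihilated by the ideal
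$$\mathfrak a=\big(\,u_1-th,\ \ \rho_k(u;\sigma_1h,\ldots,\sigma_4h^4)\ \text{ for }5-j\leq k\leq4\,\big).$$

At a complex zero of $\mathfrak a$, the polynomial $U(z)$ divides $\prod(z-\alpha_ih)$. Hence $th=u_1\in h\Sigma_j$. As $t\notin\Sigma_j$, we get $h=0$, and then $U(z)=z^j$. So the origin is the only zero of $\mathfrak a$, and its $j+1$ generators form a regular sequence. The Hilbert series of the quotient by $\mathfrak a$ is
$$\prod_{k=5-j}^4(1-z^k)\Big/\prod_{k=1}^j(1-z^k),$$
a polynomial of degree $j(4-j)=k_j-1$. Therefore $h^{k_j}\in\mathfrak a$.
\end{proof}

\section{Koszul homology and differential forms}\label{sec:koszul}

\subsection{Gorenstein duality}

Let $V=S_1$. We identify $\bigwedge^\bullet V\otimes S$ with the polynomial differential forms, graded by $\deg x_i=\deg dx_i=1$. Let $\iota$ be contraction with the Euler vector field. Then $K=(\bigwedge^\bullet V\otimes A,\iota)$ is the Koszul complex of $A$, and
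$$T_i:=H_i(K)\cong{\rm Tor}_i^S(A,\C)\cong F_i\otimes_S\C .$$
We write $T_{i,t}$ for the part of degree $t$. Under the isomorphism $T_1\cong I/\m I$, the cycle $df$ corresponds to $(\deg f)f$, for any form $f\in I$.

\begin{theorem}[Avramov--Golod \cite{AG}; see also {\cite[Theorem 3.4.5]{BH}}]\label{duality}
Since $A$ is Gorenstein, multiplication $T_{i,t}\times T_{4-i,s-t}\to T_{4,s}\cong\C$ is a perfect pairing.
\end{theorem}

Let $\Omega^p=\Omega^p_{\PP^N}|_X$. This bundle should not be confused with its quotient $\Omega^p_X$. We have the Euler sequences
\begin{equation}\label{euler}
0\to\Omega^{p+1}(t)\to\textstyle\bigwedge^{p+1}V\otimes\cO_X(t-p-1)\xrightarrow{\ \iota\ }\Omega^p(t)\to0 .
\end{equation}
Their connecting homomorphisms are nonzero scalar multiples of multiplication by $h\in H^1(X,\Omega^1)$. Since $H^0(\cO_X(t))=A_t$, the space $H^0(X,\Omega^i(t))$ consists of the cycles of $K_i$ of degree $t$. The product of cycles is the wedge product of forms.

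\begin{proposition}\label{pair}
Let $a\in H^0(\Omega^i(t))$ and $b\in H^0(\Omega^{4-i}(s-t))$. Then the class $h^n\,a\wedge b\in H^n(X,\Omega^N(s))$ is nonzero if and only if the product of the classes of $a$ and $b$ in $T_{4,s}$ is nonzero.
\end{proposition}

\begin{proof}
By \eqref{euler}, the kernel of $h:H^0(\Omega^4(s))\to H^1(\Omega^5(s))$ consists of the boundaries of $K$. For $1\leq q\leq n-1$, we have $H^q(\cO_X(m))=0$ for all $m$, as $X$ is ACM. So for these $q$ the map $h:H^q(\Omega^{q+4}(s))\to H^{q+1}(\Omega^{q+5}(s))$ is injective.
\end{proof}

\subsection{The conormal filtration}

The exact sequence $0\to\cN^*\to\Omega^1\to\Omega_X^1\to0$ gives a filtration of $\Omega^p$ by subbundles
$$\cF^j\Omega^p={\rm im}\big(\textstyle\bigwedge^j\cN^*\otimes\Omega^{p-j}\to\Omega^p\big),\qquad \cF^j\Omega^p/\cF^{j+1}\Omega^p=\bigwedge^j\cN^*\otimes\Omega_X^{p-j}.$$
We have $\cF^j\wedge\cF^l\subset\cF^{j+l}$ and $\cF^5=0$. Also $\cF^4\Omega^N=\Omega^N$. Multiplication by $h$ acts on the cohomology of each $\cF^j\Omega^\bullet(t)$. On the graded pieces it induces multiplication by $h\in H^1(X,\Omega_X^1)$.

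The following lemma is a weak form of Herzog's description of Koszul cycles \cite{He}.

\begin{lemma}\label{first}
For $i\geq1$, every class in $T_{i,t}$ is represented by a section of $\cF^1\Omega^i(t)$.
\end{lemma}

\begin{proof}
Lift a representing cycle to a polynomial form $w$ of degree $t>0$. Then $\iota w=\sum f_lw_l$, with homogeneous $f_l\in I$ and polynomial $(i-1)$-forms $w_l$. Cartan's formula gives $tw=\iota\,dw+d\,\iota w$. So in $K$, the form $w$ is homologous to the cycle $w'=\frac1t\sum df_l\wedge w_l$.

Fix a point of $X$, and trivialize $\cO_X(1)$ there. On fibres we have $V=\Omega^1\oplus\C\ell$ for some $\ell$, and $df_l\in\cN^*\subset\Omega^1$. The value of $w'$ lies both in $\cN^*\wedge\bigwedge^{i-1}V$ and in $\Omega^i$. Projecting along $\ell$ shows that it lies in $\cN^*\wedge\Omega^{i-1}$.
\end{proof}

We say that a class in $H^q(\Omega^p(t))$ \emph{lifts to} $\cF^j$ if it is the image of a class in $H^q(\cF^j\Omega^p(t))$.

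\begin{proposition}\label{push}
Let $a\in H^0(\cF^1\Omega^i(t))$.
\begin{enumerate}
\item If $t\notin\Sigma_1$, then $h^4a$ lifts to $\cF^2$.
\item If $t\notin\Sigma_1\cup\Sigma_2$, then $h^9a$ lifts to $\cF^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y\in H^q(\cF^j\Omega^p(t))$, with $j\in\{1,2\}$ and $t\notin\Sigma_j$. By Lemma \ref{kill}, the class $h^{k_j}y$ maps to zero in the cohomology of $\cF^j/\cF^{j+1}$. So it comes from $H^{q+k_j}(\cF^{j+1}\Omega^{p+k_j}(t))$. Apply this with $j=1$, and then with $j=2$.
\end{proof}

\section{Shifts in the resolution and the Hilbert series}\label{sec:shifts}

We can now compare the resolution $\mathbb F$ with the normal bundle.

\begin{theorem}\label{shifts}
If $S(-t)$ is a summand of $F_1$, $F_2$ or $F_3$, then $t\in\Sigma_1\cup\Sigma_2\cup\Sigma_3$.
\end{theorem}

\begin{proof}
Suppose that $T_{i,t}\neq0$ with $1\leq i\leq3$. By Theorem \ref{duality}, Proposition \ref{pair} and Lemma \ref{first}, there are sections
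$$a\in H^0(\cF^1\Omega^i(t)),\qquad b\in H^0(\cF^1\Omega^{4-i}(s-t))$$
with $h^n\,a\wedge b\neq0$.

Assume that $t\notin\Sigma_1\cup\Sigma_2\cup\Sigma_3$. Then $s-t\notin\Sigma_1$. By Proposition \ref{push}, the class $h^9a$ lifts to $\cF^3$ and $h^4b$ lifts to $\cF^2$. So $h^{13}a\wedge b$ lifts to $\cF^5=0$. This is a contradiction, because $n\geq13$.
\end{proof}

\begin{theorem}\label{hilb}
The numbers $\alpha_1,\ldots,\alpha_4$ are positive integers, and the Hilbert series of $A$ is
$$\frac{(1-z^{\alpha_1})(1-z^{\alpha_2})(1-z^{\alpha_3})(1-z^{\alpha_4})}{(1-z)^{N+1}} .$$
\end{theorem}

\begin{proof}
The numerator of the Hilbert series is $\phi(z)=\sum_{i,t}(-1)^i\dim T_{i,t}\,z^t$. The resolution $\mathbb F$ gives ${\rm ch}(\cO_X)=\phi(e^{-h})$ in $H^*(\PP^N,\C)=\C[h]/(h^{N+1})$. By the Grothendieck--Riemann--Roch theorem and Remark \ref{setup}(b),(c), we also have
$${\rm ch}(\cO_X)=(\deg X)\,h^4\prod_{i=1}^4\frac{1-e^{-\alpha_ih}}{\alpha_ih}=\prod_{i=1}^4(1-e^{-\alpha_ih}).$$

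Let $\Sigma=\Sigma_0\cup\cdots\cup\Sigma_4$. By Theorem \ref{shifts}, and since $F_4=S(-s)$, we can write
$$\phi(e^x)-\prod_{i=1}^4(1-e^{\alpha_ix})=\sum_{\lambda\in\Sigma}m_\lambda e^{\lambda x}$$
as entire functions of $x$. The two formulas for ${\rm ch}(\cO_X)$ say that $\sum m_\lambda\lambda^k=0$ for $0\leq k\leq N$. Since $|\Sigma|\leq16\leq N+1$, the Vandermonde determinant shows that all $m_\lambda$ vanish. Thus
$$\phi(e^x)=\prod_{i=1}^4(1-e^{\alpha_ix}).$$

The right side has a zero of order $4$ at $x=0$, and the left side has period $2\pi\sqrt{-1}$. So the right side also has a zero of order $4$ at $x=2\pi\sqrt{-1}$. Each factor has only simple zeros, since $\alpha_i\neq0$. Hence all four factors vanish there, and $\alpha_i\in\mathbb Z$. Finally, if some $\alpha_i$ were negative, then $\phi(z)=\prod(1-z^{\alpha_i})$ would have a term of negative degree.
\end{proof}

From now on we order the roots so that $\alpha_1\leq\alpha_2\leq\alpha_3\leq\alpha_4$.

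\begin{remark}\label{next}
Let $0\leq j\leq3$, and let $f_1,\ldots,f_j\in I$ be a regular sequence of forms of degrees $\alpha_1,\ldots,\alpha_j$. By Theorem \ref{hilb}, the module $I/(f_1,\ldots,f_j)$ has Hilbert series
$$\frac{\prod_{i\leq j}(1-z^{\alpha_i})}{(1-z)^{N+1}}\cdot\Big(1-\prod_{i>j}(1-z^{\alpha_i})\Big).$$
So its lowest nonzero degree is $\alpha_{j+1}$. Hence there is a form $f_{j+1}\in I$ of degree $\alpha_{j+1}$ outside $(f_1,\ldots,f_j)$. Any such form lies outside $\m I+(f_1,\ldots,f_j)$.
\end{remark}

\section{Complete intersections in codimension four}\label{sec:main}

\begin{theorem}\label{main}
Let $X\subset\PP^N$ be a smooth arithmetically Cohen--Macaulay variety of codimension $4$ over $\C$. If $N\geq17$, then $X$ is a complete intersection.
\end{theorem}

We first indicate what is left to do.

\begin{remark}
Theorem \ref{hilb} does not yet imply Theorem \ref{main}, since the forms given by Remark \ref{next} might fail to be a regular sequence. We will show that the first two of them meet transversally along $X$, and then use factoriality. As in the proof of the syzygy theorem by Evans and Griffith \cite{EG}, the point is that a minimal generator cannot vanish on a large subvariety. The equations are also chosen one at a time from the Hilbert series in \cite{Deg}.
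\end{remark}

Two preliminary results are needed. For a form $f\in I$ of degree $t$, we regard $df$ as a section of $\cN^*(t)$.

\begin{lemma}\label{detect}
Let $f\in I\setminus\m I$ be a form of degree $t\notin\Sigma_2\cup\Sigma_3$. There is a class $y\in H^9(X,\Omega_X^9\otimes\cN(-t))$ with the following property. Let $W\subset X$ be a subvariety of dimension $w\geq n-4$, and let $\nu:\widetilde W\to X$ be a resolution of singularities of $W$. Then
$$\nu^*\big(h^{w-9}\langle df,y\rangle\big)\neq0\quad\text{in }H^w(\widetilde W,\Omega^w_{\widetilde W}).$$
\end{lemma}

\begin{proof}
The cycle $df$ is nonzero in $T_{1,t}$. By Theorem \ref{duality}, Proposition \ref{pair} and Lemma \ref{first}, there is $b\in H^0(\cF^1\Omega^3(s-t))$ with $h^n\,df\wedge b\neq0$. Since $s-t\notin\Sigma_1\cup\Sigma_2$, Proposition \ref{push} lifts $h^9b$ to a class $b'\in H^9(\cF^3\Omega^{12}(s-t))$. Let $y$ be the image of $b'$ in the cohomology of
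$$(\cF^3\Omega^{12}/\cF^4\Omega^{12})(s-t)=\Omega_X^9\otimes\textstyle\bigwedge^3\cN^*(s-t)\cong\Omega_X^9\otimes\cN(-t).$$

The wedge product with $df$ kills $\cF^4$, and it maps $\cF^3\Omega^{12}(s-t)$ to $\cF^4\Omega^{13}(s)\cong\Omega^9_X$. So up to sign, $df\wedge b'$ is the class $\gamma=\langle df,y\rangle\in H^9(X,\Omega^9_X)$. As $\cF^4\Omega^N=\Omega^N$, it follows that $\int_Xh^{n-9}\gamma\neq0$.

Now $w\geq9$ and $n-w\leq4$. By Remark \ref{setup}(b), the class of $W$ in $X$ is $\frac{\deg W}{\deg X}\,h^{n-w}$. Therefore
$$\int_{\widetilde W}\nu^*(h^{w-9}\gamma)=\frac{\deg W}{\deg X}\int_Xh^{n-9}\gamma\neq0 .\qedhere$$
\end{proof}

\begin{proposition}\label{transverse}
Let $f_1\in I$ be a nonzero form of degree $\alpha_1$, and let $f_2\in I\setminus(f_1)$ be a form of degree $\alpha_2$. Then $df_1$ and $df_2$ are linearly independent at every point of $X$.
\end{proposition}

\begin{proof}
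Every element of $\Sigma_2\cup\Sigma_3$ is at least $\alpha_1+\alpha_2$, which exceeds $\alpha_2$. So by Remark \ref{next}, Lemma \ref{detect} applies to $f_2$ and to every nonzero $f\in I_{\alpha_1}$.

Let $0\neq f\in I_{\alpha_1}$, and suppose that $df$ has a zero on $X$. It is a section of a bundle of rank $4$, so its zero locus has a component $W$ of dimension at least $n-4$. Then $\nu^*df=0$ as a section of $\nu^*\cN^*(\alpha_1)$, and hence $\nu^*\langle df,y\rangle=0$. This contradicts Lemma \ref{detect}. So $df$ vanishes nowhere on $X$. If $\alpha_1=\alpha_2$, apply this to all nonzero linear combinations of $f_1$ and $f_2$, and we are done.

Suppose that $\alpha_1<\alpha_2$. The section $df_1$ defines a subbundle $\cO_X(-\alpha_1)\subset\cN^*$ whose quotient has rank $3$. If $df_1$ and $df_2$ are dependent somewhere, then they are dependent along a subvariety $W$ of dimension $w\geq n-3\geq10$. Thus $\nu^*df_2=g\,\nu^*df_1$ for a section $g$ of $\nu^*\cO_X(\alpha_2-\alpha_1)$.

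Let $y$ be the class that Lemma \ref{detect} attaches to $f_2$. The class $\langle df_1,y\rangle$ lies in $H^9(X,\Omega_X^9(\alpha_1-\alpha_2))$, so it is killed by $h$, by Lemma \ref{atiyah}. Since $w-9\geq1$, we obtain
$$\nu^*\big(h^{w-9}\langle df_2,y\rangle\big)=g\,\nu^*\big(h^{w-9}\langle df_1,y\rangle\big)=0 .$$
This again contradicts Lemma \ref{detect}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $f_1$ as in Remark \ref{next}. Since $I$ is prime and $f_1\notin\m I$, the form $f_1$ is irreducible. So the next form $f_2$ is a nonzerodivisor modulo $f_1$. Let $B=S/(f_1,f_2)$ and $Y={\rm Proj}(B)$.

By Proposition \ref{transverse}, the singular locus of the scheme $Y$ is disjoint from $X$. As $X$ has codimension $4$ in $\PP^N$, this locus has dimension at most $3$. So the singular locus of the complete intersection $B_\m$ has dimension at most $4$, whereas $\dim B_\m=N-1\geq16$. By a theorem of Grothendieck \cite[Expos\'e XI, Corollaire 3.14]{G}, a local complete intersection ring that is factorial in codimension at most $3$ is factorial. Hence $B_\m$ is a unique factorization domain. A standard graded ring embeds in its localization at $\m$, so $B$ is a domain.

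Choose $f_3$ as in Remark \ref{next}. It lies in the prime ideal $IB_\m$ but not in $\m IB_\m$. So it is irreducible in $B_\m$, and therefore prime. It follows that $f_1,f_2,f_3$ is a regular sequence and that $B/(f_3)$ is a domain.

The last form $f_4$ is then a nonzerodivisor on $B/(f_3)$. By Theorem \ref{hilb}, the rings $S/(f_1,f_2,f_3,f_4)$ and $S/I$ have the same Hilbert series. Hence $I=(f_1,f_2,f_3,f_4)$.
\end{proof}

Taking linear sections gives a statement about rings.

\begin{corollary}\label{cor}
Let $J\subset S$ be a homogeneous ideal of height $4$ such that $S/J$ is Cohen--Macaulay of dimension at least $14$. If $S/J$ is regular in codimension $13$, then $J$ is generated by four elements.
\end{corollary}

\begin{proof}
The singular locus of $Z={\rm Proj}(S/J)$ is empty or has codimension at least $14$ in $Z$. By Bertini's theorem, a general linear section of $Z$ of dimension $13$ is smooth. This section is ACM, hence connected, and it has codimension $4$ in $\PP^{17}$. Its ideal has the same Betti numbers as $J$. Now apply Theorem \ref{main}.
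\end{proof}

\section{Examples}\label{sec:ex}

The first example shows that all three sets in Theorem \ref{shifts} are needed. The second shows that Theorem \ref{main} fails for $N=10$.

\begin{example}
Let $X$ be a smooth complete intersection of degrees $d_1,\ldots,d_4$. Then $\cN=\bigoplus\cO_X(d_i)$, and the $\alpha_i$ are the $d_i$. The space $T_j$ is spanned by the products of $j$ of the forms $df_i$. These are sections of $\cF^j\Omega^j=\bigwedge^j\cN^*$, and their degrees are exactly the elements of $\Sigma_j$.
\end{example}

\begin{example}\label{pf}
Let $Y\subset\PP^{10}$ be the cone, with vertex a point, over the Grassmannian ${\rm Gr}(2,5)\subset\PP^9$. Let $X$ be its intersection with a general hypersurface of degree $d\geq2$. This hypersurface misses the vertex, so $X$ is a smooth arithmetically Gorenstein sixfold of codimension $4$. Its ideal is minimally generated by five Pfaffians and one form of degree $d$, so it is not a complete intersection.
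\end{example}

\begin{remark}\label{last}
Let $N_0$ be the least integer such that Theorem \ref{main} holds for all $N\geq N_0$. By Example \ref{pf} and Theorem \ref{main}, we have $11\leq N_0\leq17$. Hartshorne's conjecture predicts $N_0\leq13$. Our bound $\dim X\geq13$ is the sum $4+5+4$ of the exponents used in the proof of Theorem \ref{shifts}. To reach the conjectured range $\dim X\geq9$ by this method, one would have to lower that sum by $4$, and we have not been able to do so.
\end{remark}

\end{document}
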